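\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\scP}{\mathcal{P}}
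\newcommand{\scR}{\mathcal{R}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfh}{\mathfrak{h}}
\renewcommand{\epsilon}{\varepsilon}

\title{$Z$-critical K\"ahler metrics and stability at large volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an analytically K-semistable polarised manifold admits $Z$-critical K\"ahler metrics of bounded curvature at large volume if and only if it is asymptotically $Z$-polystable. Automorphisms, obstructed deformations and higher Chern classes are allowed, and stability is tested on all test configurations. The main new ingredient is a coercivity estimate for the K-energy, which shows that every test configuration with vanishing Donaldson--Futaki invariant is smooth. We also construct a K-unstable threefold with discrete automorphism group which admits $Z$-critical metrics at all large volumes. Thus, without a curvature bound, the conjectured equivalence between existence and stability is false.
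\end{abstract}

\maketitle

\section{Introduction}

A central charge $Z_k(X,L)$ is a polynomial in a parameter $k$ whose coefficients are intersection numbers on a polarised variety. To such a charge, Dervan \cite{Der} attaches both a stability condition and an equation for K\"ahler metrics in $c_1(L)$, whose solutions are called \emph{$Z_k$-critical}. As $k\to\infty$ these reduce to K-stability and to the constant scalar curvature K\"ahler (cscK) equation. He conjectures that at large volume, and for discrete automorphism group, the equation is solvable exactly when $(X,L)$ is stable \cite[Conjecture 1.1]{Der}.

His main theorem concerns \emph{analytically K-semistable} manifolds, namely those with a test configuration whose central fibre $(X_0,L_0)$ is smooth and carries a cscK metric $\omega_0$. It states that asymptotic $Z$-stability implies existence for $k\gg0$, provided that $\Aut(X,L)$ is discrete, that the deformations of $X_0$ are unobstructed, and that $Z$ is \emph{admissible}. Admissibility consists of sign conditions, the vanishing of several coefficients of $Z$, and an extension property for the auxiliary forms $\theta$ in the equation. The converse proved there is local in two respects: it applies only to metrics arising from the Kuranishi family of $X_0$, and gives stability only for test configurations inside that family.

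We remove the hypotheses on automorphisms and obstructions and the vanishing conditions, and make the converse global in both respects. The signs are replaced by the weaker condition of \emph{ellipticity} (Definition \ref{def:elliptic}). The extension property is retained as condition (E) of Section \ref{sec:slice}, and is empty when there are no auxiliary forms.

\begin{theorem}\label{thm:main}
Let $(X,L)$ be analytically K-semistable. Let $Z$ be a non-degenerate elliptic central charge satisfying \textup{(E)}, possibly involving higher Chern classes. The following are equivalent:
\begin{enumerate}[(i)]
\item $(X,L)$ is asymptotically $Z$-polystable;
\item for all $k\gg0$ there is a $Z_k$-critical metric in $c_1(L)$, and these metrics converge smoothly to $(X_0,\omega_0)$ modulo diffeomorphisms;
\item for some sequence $k_j\to\infty$ there are $Z_{k_j}$-critical metrics in $c_1(L)$ for which the curvature tensor, $\theta$, and each of their covariant derivatives are bounded independently of $j$.
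\end{enumerate}
If $Z$ has rank one and $\Rea(a_2\rho_{n-2})>0$, as for the admissible charges of \cite[Section 3]{Der}, it suffices in (iii) that the Ricci curvature and $\theta$ be bounded.
\end{theorem}

No bound on the diameter or the injectivity radius is assumed in (iii). If one adds a diameter bound, analytic K-semistability becomes part of the conclusion, which gives a criterion valid on every polarised manifold (Corollary \ref{cor:all}).

The global converse rests on a result about the cscK problem itself.

\begin{theorem}\label{thm:structure}
Let $(X,L)$ be analytically K-semistable.
\begin{enumerate}[(i)]
\item Every normal test configuration with vanishing Donaldson--Futaki invariant has smooth central fibre, and this fibre in turn degenerates to $(X_0,L_0)$.
\item Every sequence of K\"ahler metrics in $c_1(L)$ whose scalar curvatures tend uniformly to a constant converges to $(X_0,\omega_0)$ in $C^{1,\alpha}$, modulo diffeomorphisms.
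\end{enumerate}
\end{theorem}

It is natural to ask whether the curvature bound in Theorem \ref{thm:main} is needed, since the conjecture has none. Our last result disproves the conjecture at arbitrarily large volume.

\begin{theorem}\label{thm:counter}
There is a K-unstable smooth polarised threefold $(X,L)$, with discrete automorphism group, which admits $Z_k$-critical metrics for all $k\gg0$ for each of the charges
\begin{align*}
Z^+_k&=ik^3L^3-k^2K_X\cdot L^2+k\,(K_X^2+40c_2(X))\cdot L,\\
Z^-_k&=ik^3L^3-k^2K_X\cdot L^2-k\,K_X^2\cdot L.
\end{align*}
\end{theorem}

K-instability implies $Z_k$-instability for all $k\gg0$. The charge $Z^+$ is elliptic and satisfies the sign and vanishing conditions of \cite[Section 4.3]{Der}. The charge $Z^-$ has the opposite sign, but involves only $K_X$. Two questions are not settled here: whether the curvature bound can be dropped for analytically K-semistable manifolds, and whether stability implies existence for non-elliptic charges.

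The proof of Theorem \ref{thm:main} has three steps.
\begin{enumerate}[(i)]
\item We show that the K-energy grows linearly with the distance to a finite-dimensional set of potentials, which comes from a slice to $X_0$ in the Hilbert scheme. This gives Theorem \ref{thm:structure}.
\item We reduce the equation to the slice. In suitably weighted norms the sixth-order equation is a regular perturbation of the cscK equation, so no approximate solutions are needed.
\item We show that the reduced energy is convex, and minimise it on a single orbit. The singularities of the slice then play no role.
\end{enumerate}

\subsection*{Earlier work}
The reduction to a finite-dimensional moment map follows Br\"onnle, Sz\'ekelyhidi and Dervan \cite{Bro,Sze,Der}. Related local results are due to Dervan--McCarthy--Sektnan for bundles \cite{DMS}, to Sektnan--Tipler for varying K\"ahler classes \cite{ST}, and to Ortu \cite{Ort}, who also works orthogonally to the stabiliser. The equation for higher Chern classes and its moment map property are due to Dervan--Hallam \cite{DH}. We know of no earlier strengthening of Dervan's existence theorem.

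Theorem \ref{thm:structure} (i) is an analogue of a theorem of Li--Wang--Xu for Fano varieties \cite{LWX}. When $X=X_0$ it amounts to the K-polystability of cscK manifolds \cite{BDL20}, which we use. Part (ii) extends the uniqueness of cscK degenerations due to Chen--Sun \cite{CS}. Our argument adapts the compactness method of Darvas--Rubinstein \cite{DR} to a family; lower semicontinuity of the K-energy in one-parameter families was proved by Pan--T\^o--Trusiani \cite{PTT}. K-semistability alone would not suffice, since Tian--Zhang exhibit almost cscK metrics which develop cusps \cite{TZ}. Finally, Liu has announced a K-polystable manifold with no cscK metric \cite{Liu}. That example has continuous automorphisms, and concerns the implication opposite to the one refuted in Theorem \ref{thm:counter}.

\section{Central charges and the $Z$-critical equation}

Let $(X,L)$ be a smooth polarised variety of dimension $n$ and volume $V=L^n$. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\Ric\omega=-dd^c\log\omega^n$, $\Delta=\tr_\omega dd^c$ and $S=\tr_\omega\Ric\omega$. The average of $S$ is $\hat S$, and $\D=\bar\partial\nabla^{1,0}$. Throughout, $\epsilon=1/k$.

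\subsection{Stability}
A \emph{central charge} is an expression
$$Z_k(X,L)=\sum_{l=0}^nk^l\int_XL^l\cdot\Gamma_{n-l}.$$
Here $\Gamma_j$ is a complex linear combination of classes $P(TX)\cdot\Theta$ of bidegree $(j,j)$, where $P$ is an invariant polynomial and $\Theta$ is a class with a fixed closed $(p,p)$-representative. We write $\theta$ for any of these representatives. We always assume that $Z$ is \emph{non-degenerate}: $\Gamma_0=i$ and $\Gamma_1=\rho_{n-1}K_X$, with $\Rea\rho_{n-1}<0$. We say $Z$ has \emph{rank one} if, as in \cite[Section 2]{Der}, $\Gamma_{n-l}$ is the part of degree $n-l$ of $\rho_l(\sum_ja_jK_X^j)\cdot\Theta$.

Test configurations $(\X,\L)$ are normal and relatively ample, and are compactified over $\pr^1$ when taking intersection numbers. The number $Z_k(\X,\L)$ is obtained by replacing $L^l$ with $\L^{l+1}/(l+1)$ and $TX$ with $T_{\X/\pr^1}$, and pulling $\Theta$ back from $X$ to a common resolution. Set
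$$\DF_\epsilon(\X,\L)=-\frac{nV}{\epsilon\Rea\rho_{n-1}}\Ima\frac{Z_k(\X,\L)}{Z_k(X,L)}.$$
This is a rational function of $\epsilon$. Its value at $0$ is the Donaldson--Futaki invariant $\DF=\frac{\hat S}{n+1}\L^{n+1}+K_{\X/\pr^1}\cdot\L^n$.

\begin{definition}
$(X,L)$ is \emph{asymptotically $Z$-polystable} if each test configuration satisfies $\DF_\epsilon\geq0$ for all small $\epsilon>0$, with strict inequality unless it is a product, that is, unless its central fibre is isomorphic to $(X,L)$.
\end{definition}

If $\X$ has singular central fibre, the higher terms of $\DF_\epsilon$ need not be defined. When $\DF\neq0$ they cannot affect the sign for small $\epsilon$, and we use the sign of $\DF$. When $\DF=0$, Theorem \ref{thm:structure} shows that they are defined in our setting. For discrete automorphism group, the definition is the asymptotic $Z$-stability of \cite{Der}.

\subsection{The equation}
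Let $R$ be $\frac{i}{2\pi}$ times the curvature of a K\"ahler metric $\omega\in c_1(L)$. To a term $L^l\cdot P(TX)\cdot\Theta$, with $P$ of degree $j$, associate the function $\tilde Z(\omega)$ such that for all $\psi$
$$\int_X\psi\tilde Z(\omega)\omega^n=\int_X\psi\,\omega^l\wedge P(R)\wedge\theta-\frac{j}{l+1}\int_X\omega^{l+1}\wedge P(\omega^{-1}dd^c\psi,R,\dots,R)\wedge\theta .$$
Linearity defines $\tilde Z_k(\omega)$; integrating by parts recovers the operators of \cite{Der,DH}. The metric is \emph{$Z_k$-critical} if $\tilde Z_k(\omega)/Z_k(X,L)$ is real and positive. For metrics with bounded curvature derivatives, positivity is automatic when $k\gg0$. Reality is the vanishing of
\begin{equation}\label{eq:P}
\scP_\epsilon(\omega)=\frac{nV}{\epsilon\Rea\rho_{n-1}}\Ima\frac{\tilde Z_k(\omega)}{Z_k(X,L)}=S-\hat S+\epsilon\Big(A_\epsilon+\frac{dd^cT_\epsilon}{\omega^n}\Big).
\end{equation}
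The function $A_\epsilon$ and the form $T_\epsilon$ are polynomials in $R$ and $\theta$, with coefficients regular at $\epsilon=0$. Expand $\scP_\epsilon=\sum_j\epsilon^j\scP^{(j)}$.

\begin{definition}\label{def:elliptic}
$Z$ is \emph{elliptic} if one of the following holds. Either every $\scP^{(j)}$ has order at most four in the K\"ahler potential, or the first coefficient $\scP^{(m)}$ of higher order has sixth-order elliptic linearisation at $(X_0,\omega_0)$, with symbol of the same sign as that of $\Delta^3$.
\end{definition}

\begin{example}
Suppose $Z$ has rank one, and put $c=2\Rea(a_2\rho_{n-2})/((n-1)|\Rea\rho_{n-1}|)$. If $c\neq0$, collecting the Laplacian terms gives
\begin{equation}\label{eq:rankone}
\scP_\epsilon=(1-c\epsilon\Delta)(S-\hat S+\epsilon B_\epsilon)+\epsilon A'_\epsilon,
\end{equation}
where $A'_\epsilon$ and $B_\epsilon$ are polynomials in $\Ric\omega$ and $\theta$ with bounded coefficients. The linearisation of $S$ is $-\Delta^2$ to top order. So $Z$ is elliptic whenever $c>0$, whatever its other coefficients are.
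\end{example}

\begin{example}
The deformed cscK equation of \cite{Der} corresponds to $Z_k=i(kL+iK_X)^n$. Here $c=0$, so the sign condition of \cite{Der} is in fact not met. Let $\sigma_2=\frac12(S^2-|\Ric|^2)$ and $n\geq3$. Then $\scP^{(1)}=0$, and $\scP^{(2)}=\Delta(\sigma_2-\hat SS)$ up to fourth-order terms. At $\omega_0$ the latter linearises to $\Delta\langle\Ric\omega_0,dd^c\Delta\psi\rangle$ to top order. Thus Theorem \ref{thm:main} applies to this equation when $\Ric\omega_0>0$.
\end{example}

\subsection{The $Z$-energy}
Integrate against $\theta$ the Bott--Chern forms of $c_1(L)^{l+1}P(TX)/(l+1)$, and combine the results as in the definition of $\DF_\epsilon$. This gives a functional $E_\epsilon$ on K\"ahler potentials with
$$dE_\epsilon(\dot\psi)=-\int_X\dot\psi\,\scP_\epsilon(\omega_\psi)\,\omega_\psi^n,$$
and $E_0$ is the K-energy $\M$. For potentials parametrised by a complex manifold $N$, one has
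\begin{equation}\label{eq:fibre}
dd^cE_\epsilon=\int_{X\times N/N}\eta_\epsilon .
\end{equation}
Here $\eta_\epsilon$ is the same combination of the forms $\frac1{l+1}\omega_N^{l+1}\wedge P(R_N)\wedge\theta$, where $\omega_N=\omega+dd^c\psi$ on $X\times N$ and $R_N$ is the curvature of the vertical tangent bundle. Its coefficients are regular at $\epsilon=0$. These are the standard variation and transgression formulae for Bott--Chern forms \cite{Don85,Tia}; see also \cite[Sections 3.2 and 4.2]{Der}.

\section{The K-energy of an analytically K-semistable manifold}

In this section and the next, $(X,L)$ is analytically K-semistable.

\subsection{A slice in the Hilbert scheme}\label{sec:slice}
Replacing $L$ with a multiple only rescales $k$. We may therefore assume that $L_0$ has no higher cohomology, that $X_0\subset\pr^N$ is embedded by $|L_0|$, and that the degeneration is $\lambda(t)X\to X_0$ for a one-parameter subgroup $\lambda$ of $GL(N+1)$. Let $G$ be the identity component of the stabiliser of $X_0$. By the Matsushima--Lichnerowicz theorem, $G=K^\C$ for a compact group $K$ preserving $\omega_0$. We may assume $K\subset U(N+1)$. Write $\mfm=i\Lie K$, so that $G=K\exp\mfm$.

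Embed the Hilbert scheme equivariantly in a projective space. A $G$-invariant affine chart centred at $[X_0]$ is a representation of $G$. Choose an invariant complement $W$ to $\mathfrak{gl}\cdot[X_0]$ in this chart, and an invariant complement $\mathfrak p$ to $\mathfrak g$ in $\mathfrak{gl}$. Then $(p,w)\mapsto e^pw$ is a local biholomorphism at the origin. Write $\lambda(t)[X]=e^{p(t)}w(t)$ for small $t$. Uniqueness of this decomposition gives $w(t)=\lambda(t/t_0)w(t_0)$. So $b=w(t_0)$ represents $(X,L)$, and $0$ lies in $Y=\overline{Gb}$.

The vector $b$ has no $G$-invariant component. We discard the trivial summands of $W$, so that \emph{$W$ has no non-zero invariant vectors}. Fix a $K$-invariant Hermitian norm on $W$ and put
$$Y_r=\{s\in Y:|s|\leq r\},\qquad G_r=\{g\in G:|gb|\leq r\}.$$
The radius $r$ will be decreased finitely many times, and we move $b$ in its orbit so that $b\in Y_r$. We identify $X$ with $X_b$, where $X_s$ denotes the subvariety corresponding to $s\in Y$. We often use that $\tau\mapsto|e^{\tau v}s|^2$ is convex for $v\in\mfm$.

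\begin{lemma}\label{lem:git}
\begin{enumerate}[(i)]
\item Let $T\subset K$ be a torus, possibly trivial, with centraliser $H$ in $G$. There is a constant $C$ with the following property. For each $T$-fixed $s\in Y$ there is an integral $v\in\mfm\cap\Lie H$ with $|v|\leq C$, such that $s$ is a sum of eigenvectors of $v$ with eigenvalues at most $-1$.
\item For $s\in Y$, the manifold $(X_s,\scO(1))$ is isomorphic to $(X,L)$ only if $s\in Gb$. It admits a cscK metric only if $s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $s'$ be a vector of least norm in $\overline{Hs}$. The linear moment map of $K$ at $s'$ is $T$-invariant, so lies in $\Lie H$. By minimality it is also orthogonal to $\Lie H$, so it vanishes. By the Kempf--Ness theorem $Gs'$ is closed, and hence $s'=0$, since $Y$ contains only one closed orbit. The Hilbert--Mumford criterion for $H$ now gives a one-parameter subgroup driving $s$ to $0$. After conjugating within its parabolic subgroup, it is generated by an element of $\mfm$. Up to conjugation by $K\cap H$, this element can be chosen to depend only on a set of weights of $W$, and there are finitely many such sets.

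(ii) By (i) we may assume $s$ is small; in particular $X_s$ is smooth and linearly normal. The map $p\mapsto p\cdot s$ is injective on $\mathfrak p$, with image meeting $W$ trivially, while $\mathfrak gs\subset W$. So the Lie algebra of $\Aut(X_s,\scO(1))$ is the stabiliser $\mathfrak g_s$. Its dimension jumps on $Y\setminus Gb$, which proves the first claim.

By (i), $X_s$ has a test configuration with central fibre $X_0$, whose invariant $\DF$ is a Futaki invariant of $X_0$ and so vanishes. If $X_s$ is cscK, it is K-polystable \cite{BDL20}, so $X_s\cong X_0$. Then $\mathfrak g_s=\mathfrak g$, and $s=0$.
\end{proof}

If $v\in\mfm$ is integral and $e^{\tau v}s$ is bounded as $\tau\to+\infty$, the map $t\mapsto t^{-v}s$ extends over $t=0$. It defines a test configuration $\X_{s,v}$ for $X_s$, with smooth central fibre.

Let $\pi:U\to X_0$ be a $K$-invariant tubular neighbourhood in $\pr^N$. For $s\in Y_r$ we use the diffeomorphism $\pi:X_s\to X_0$ to view functions on $X_s$ as functions on $X_0$. Locally $X_s$ is a graph $z''=f(z',s)$, where $f$ is holomorphic on the Hilbert scheme and so extends holomorphically to a ball $B\subset W$. Using a partition of unity and averaging over $K$, the coefficients of our operators on $X_s$ thus extend smoothly and equivariantly to $s\in B$. The extension hypothesis of \cite[Section 3]{Der} takes the following form on this slice.

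\smallskip
\noindent\textbf{(E)} Each $\theta$, viewed on $G_r\times X$, is the pullback of a smooth $K$-invariant form on $B\times U$ under $(g,x)\mapsto(gb,gx)$.
\smallskip

Write $\omega_0=\omega_{FS}+dd^c\phi_0$ on $X_0$, extend $\phi_0$ to a $K$-invariant function on $\pr^N$, and put $\hat\omega=\omega_{FS}+dd^c\phi_0$. Then $\omega_s=\hat\omega|_{X_s}$ is K\"ahler for $s\in Y_r$. We have $g^*\hat\omega=\hat\omega+dd^c\phi_g$, where
$$\phi_g(z)=\log\frac{|gz|^2}{|z|^2}+\phi_0(gz)-\phi_0(z).$$
The map $u\mapsto(u-\phi_g)\circ g^{-1}$ identifies potentials on $(X_s,\omega_s)$ with potentials on $(X_{gs},\omega_{gs})$. For a path of potentials, we write $c(\phi)=\ddot\phi-|\partial\dot\phi|^2$ for the geodesic curvature.

\begin{lemma}\label{lem:path}
Let $\Psi$ be a smooth $K$-invariant function on $B\times U$ such that $\Omega=\hat\omega+dd^c\Psi$ is positive on $\{0\}\times X_0$. For small $r$ there is a constant $C$ such that, for all $s\in Y_r$ and $v\in\mfm$, the path $\phi_\tau=\phi_{e^{\tau v}}+\Psi(e^{\tau v}s,e^{\tau v}\,\cdot\,)$ on $X_s$ satisfies at $\tau=0$
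$$|c(\phi)|\leq C|vs|^2,\qquad\|\D\dot\phi\|_{L^2}\geq C^{-1}|vs|.$$
\end{lemma}

\begin{proof}
A vector $u\in W\cap T_s\Hilb$ determines a holomorphic normal field along $X_s$, given locally by $\partial_sf\cdot u$. Let $\nu(s,u)$ be its lift to $T\pr^N|_{X_s}$ for which $(u,\nu)$ is $\Omega$-orthogonal to $TX_s$. This is linear in $u$, and depends continuously on $(s,u)$ with all its derivatives.

For complex $\zeta$ with real part $\tau$, the form $\omega_s+dd^c\phi_\tau$ is the pullback of $\Omega$ by $(\zeta,x)\mapsto(e^{\zeta v}s,e^{\zeta v}x)$. The horizontal lift of $\partial_\zeta$ maps to $(vs,\nu(s,vs))$. Up to constant factors, $c(\phi)$ is the value of $\Omega$ on this vector and its conjugate, and $\D\dot\phi=\bar\partial\nu(s,vs)$. This gives the first estimate.

If the second fails for every $r$, then in the limit we obtain a unit vector $u\in W\cap T_0\Hilb$ with $\nu(0,u)$ holomorphic. By the Euler sequence, $H^0(X_0,T\pr^N)/\mathfrak{gl}$ embeds in $H^1(X_0,\scO)$, on which the connected group $G$ acts trivially. So $u$ is invariant modulo $\mathfrak{gl}\cdot[X_0]$, and hence invariant. This contradicts the choice of $W$.
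\end{proof}

\begin{corollary}\label{cor:quasi}
Suppose $v\in\mfm$ and $e^{Tv}\in G_r$. The weak geodesic $u_\tau$, $0\leq\tau\leq T$, from $0$ to $\phi_{e^{Tv}}$ satisfies $|u_\tau-\phi_{e^{\tau v}}|\leq C$, with $C$ independent of $v$ and $T$.
\end{corollary}

\begin{proof}
The function $\varrho(\tau)=|e^{\tau v}b|^2\leq r^2$ has $\varrho''=4|ve^{\tau v}b|^2$. By the lemma with $\Psi=0$, the path $\phi_{e^{\tau v}}+C\varrho$ has non-negative geodesic curvature, and $\phi_{e^{\tau v}}-C\varrho$ has non-positive geodesic curvature. Now apply the maximum principle.
\end{proof}

\subsection{Compactness in the family}
Let $(\E^1,d_1)$ be the space of finite energy potentials. We use the following known results.
\begin{enumerate}
\item[(K1)] $d_1(u,v)$ is comparable to $\int|u-v|(\omega_u^n+\omega_v^n)$, with dimensional constants \cite{Dar}.
\item[(K2)] $\M$ extends to $\E^1$, and is convex and continuous along finite energy geodesics with endpoints of finite K-energy. The distance between two such geodesics is convex. Every potential of finite K-energy is a $d_1$-limit of smooth potentials with convergent entropy and K-energy \cite{BB,BDL17}.
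\item[(K3)] If $u$ is smooth, then $\M(v)\geq\M(u)-\|S(\omega_u)-\hat S\|_{L^\infty}d_1(u,v)$ for all $v$. This follows from the subslope inequality of \cite{BB}.
\item[(K4)] Minimisers of $\M$ on $\E^1$ are smooth and cscK \cite{CC}. On $X_0$ they are the $\phi_g$ with $g\in G$, by uniqueness \cite{BB}.
\item[(K5)] Normalised K\"ahler potentials with bounded scalar curvature and bounded entropy are bounded in $W^{4,p}$ for all $p<\infty$, and their metrics are uniformly equivalent to the background \cite{CC}. The background enters these estimates only through bounds on its curvature and derivatives, its Sobolev and Green's function constants, and Tian's exponential integrability estimate. They are therefore uniform over $Y_r$.
\end{enumerate}

Let $\M_s$ be the K-energy of $(X_s,\omega_s)$, with $\M_s(0)=0$, and put $m(s)=-\inf\M_s$. The next lemma is a uniform version of an argument of Chen and Tosatti; see \cite{Tos}.

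\begin{lemma}\label{lem:m}
On $Y_r$ the function $m$ is lower semicontinuous, and $0\leq m(s)\leq C|s|$.
\end{lemma}

\begin{proof}
A smooth potential on $X_s$ extends to nearby fibres, with continuously varying K-energy. This gives semicontinuity. Take $v$ as in Lemma \ref{lem:git} (i). The path $\phi_{e^{\tau v}}$ has bounded speed, and along it $|S-\hat S|\leq Ce^{-\tau}|s|$. Hence $\M_s(\phi_{e^{\tau v}})\geq-C|s|$. Applying (K3) at $\phi_{e^{\tau v}}$ and letting $\tau\to\infty$ gives $\M_s\geq-C|s|$.
\end{proof}

\begin{proposition}\label{prop:compact}
Let $s_j\in Y_r$ and $u_j\in\E^1(X_{s_j})$. Suppose that $d_1(0,u_j)$ is bounded and that $\M_{s_j}(u_j)+m(s_j)\to0$. Then $s_j\to0$, and along a subsequence $d_1(u_j,\phi_g)\to0$ for some $g\in G$.
\end{proposition}

\begin{proof}
We may assume that $s_j\to s$ and, by (K2), that $u_j$ is smooth. By (K1), $\sup u_j$ is bounded. Since $G$ contains the scalars, we may assume $u_j\leq0$. We begin with two estimates which are uniform over $Y_r$, for smooth potentials in a fixed $d_1$-ball. In these, $\omega$ denotes the reference metric of the fibre.

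The Chen--Tian formula reads $\M(u)=\int f_u\log f_u\,\omega^n+\scR(u)$, where $f_u=\omega_u^n/\omega^n$ and
$$\scR(u)-\scR(v)=\int(u-v)\Big(\frac{\hat S}{n+1}\sum_{i=0}^n\omega_u^i\wedge\omega_v^{n-i}-\Ric\omega\wedge\sum_{i=0}^{n-1}\omega_u^i\wedge\omega_v^{n-1-i}\Big).$$
Put $I(u,v)=\int(u-v)(\omega_v^n-\omega_u^n)$. The first estimate is
\begin{equation}\label{eq:holder}
\|\nabla(u-v)\|_{L^2(\omega)}+|\scR(u)-\scR(v)|\leq CI(u,v)^{1/2^n}.
\end{equation}
Let $\Pi$ be any product of $n-1$ of the forms $\omega,\omega_u,\omega_v$. Then \cite[Lemma 1.9]{BBEGZ}, applied with the potential $(u+v)/3$, gives
$$\int d(u-v)\wedge d^c(u-v)\wedge\Pi\leq CI(u,v)^{1/2^{n-1}}.$$
In the formula for $\scR$, replace the factors $\omega_u$ and $\omega_v$ by $\omega$, one at a time. Each error is controlled by integration by parts, Cauchy--Schwarz and the bound $\pm\Ric\omega\leq C\omega$. What remains is $\int(u-v)(\hat S-S(\omega))\omega^n$, which is controlled by the Poincar\'e inequality. This proves \eqref{eq:holder}.

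The second estimate is
\begin{equation}\label{eq:exp}
\int e^{p|u|}\omega^n\leq C_p\quad\text{for every }p.
\end{equation}
Assume $u\leq0$ and $p\geq1$, and let $w$ be the largest $\omega$-psh function below $pu$. Then $\omega_w^n$ is the restriction of $(\omega+p\,dd^cu)^n$ to the contact set \cite{Ber19}. On that set $0\leq\omega+p\,dd^cu\leq p\omega_u$. Hence
$$-V\sup w\leq\int|w|\,\omega_w^n\leq p^{n+1}\int|u|\,\omega_u^n\leq C_p.$$
Tian's estimate $\int e^{-\alpha(w-\sup w)}\omega^n\leq C$ holds with $\alpha>0$ and $C$ uniform over $Y_r$. Since $w\leq pu$, this gives \eqref{eq:exp}.

We use \eqref{eq:exp} through the following fact. Suppose that $w_j\to w$ almost everywhere, that the $w_j$ satisfy \eqref{eq:exp}, and that densities $f_j$ of bounded entropy converge weakly to $f$. Then
\begin{equation}\label{eq:ui}
\int|w_j-w|f_j\to0,\qquad\int w_jf_j\to\int wf.
\end{equation}
Indeed, Young's inequality $p|w|f\leq e^{p|w|}+f\log f-f$, with $p$ large, gives uniform integrability, and Egorov's theorem applies.

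By \eqref{eq:holder} with $v=0$, the $u_j$ are bounded in $W^{1,2}$, and the densities $f_j=f_{u_j}$ have bounded entropy. Pass to a subsequence so that $u_j\to u'$ weakly in $W^{1,2}$ and almost everywhere, and $f_j\to f$ weakly in $L^1$. The entropy of $f$ is at most the lower limit of the entropies. So there is $u\in\E^1(X_s)$ with $\omega_u^n=f\omega_s^n$ \cite{BBEGZ}.

Choose smooth $v_i\to u$ as in (K2), and extend each $v_i$ to the nearby fibres. Applying \eqref{eq:ui} first in $j$ and then in $i$ gives
$$\lim_{j\to\infty}I(u_j,v_i)=\int(u'-v_i)(f_{v_i}-f)\,\omega_s^n\longrightarrow0\quad\text{as }i\to\infty.$$
By \eqref{eq:holder}, $u'-u$ is constant and $\scR(u_j)\to\scR(u)$. Together with Lemma \ref{lem:m}, this gives
$$\M_s(u')\leq\liminf\M_{s_j}(u_j)=\liminf(-m(s_j))\leq-m(s).$$
So $u'$ is a minimiser. By (K4) and Lemma \ref{lem:git} (ii), $s=0$ and $u'=\phi_g$ for some $g$. Finally, (K1) and \eqref{eq:ui} give $d_1(u_j,\phi_g)\to0$.
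\end{proof}

\subsection{Coercivity}
Let $\Sigma=\{\phi_g:g\in G_r\}\subset\E^1(X)$. Part (ii) of the next result implies Theorem \ref{thm:structure} (ii).

\begin{theorem}\label{thm:coercive}
\begin{enumerate}[(i)]
\item There is a constant $C$ such that $\M(u)\geq C^{-1}d_1(u,\Sigma)-C$ for all $u\in\E^1(X)$.
\item Let $u_j$ be smooth potentials with $\|S(\omega_{u_j})-\hat S\|_{L^\infty}\to0$. Then there are $g_j\in G$ with $g_jb\to0$, such that the potentials $(u_j-\phi_{g_j})\circ g_j^{-1}$ on $X_{g_jb}$ are bounded in $W^{4,p}$ for all $p<\infty$, and tend to $0$ in $C^{3,\alpha}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Normalise so that $\inf\M=0$. Then $\M(\phi_g)=m(gb)$. Put $A_\delta=\{\M\leq\delta\}$.

Suppose $\M(u_j)\to0$ and $d_1(u_j,\Sigma)$ is bounded. Transport $u_j$ to the fibre of a nearby point of $\Sigma$, and apply Proposition \ref{prop:compact}. Since this applies to every subsequence, there are $g_j$ with
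\begin{equation}\label{eq:close}
g_jb\to0,\qquad d_1(u_j,\phi_{g_j})\to0.
\end{equation}
Hence there is $\delta_0>0$ such that no point of $A_{\delta_0}$ is at distance exactly $1$ from $\Sigma$. But $A_{\delta_0}$ is connected by (K2), and meets $\Sigma$ by Lemma \ref{lem:m}. So $A_{\delta_0}$ lies within distance $1$ of $\Sigma$.

Fix $\delta\leq\delta_0$. By Lemmas \ref{lem:git} (i) and \ref{lem:m}, each point of $\Sigma$ is joined to $A_{\delta/2}$ by a path of uniformly bounded length. So $A_\delta$ lies within some distance $D_\delta$ of $A_{\delta/2}$.

Suppose $\delta<\M(u)<\infty$, and choose $a\in A_{\delta/2}$ with $d_1(u,a)\leq d_1(u,A_{\delta/2})+1$. The geodesic from $a$ to $u$ contains a point $a'$ with $\M(a')=\delta$. Since $d_1(u,A_{\delta/2})\leq d_1(u,a')+D_\delta$, we have $d_1(a,a')\leq D_\delta+1$. By convexity,
\begin{equation}\label{eq:slope}
\M(u)-\M(a)\geq\frac{\delta}{2(D_\delta+1)}\,d_1(u,a).
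\end{equation}
Taking $\delta=\delta_0$ proves (i).

In the situation of (ii), comparing \eqref{eq:slope} with (K3) shows that $\M(u_j)\leq\delta$ for large $j$. Thus $\M(u_j)\to0$, and \eqref{eq:close} holds. The transported potentials tend to $0$ in $d_1$ and have bounded K-energy, hence bounded entropy. Now (K5) gives the result.
\end{proof}

\subsection{Test configurations with vanishing invariant}
Together with Lemma \ref{lem:git} (i), the following proves Theorem \ref{thm:structure} (i).

\begin{theorem}\label{thm:zero}
Every test configuration $(\X,\L)$ for $(X,L)$ has $\DF\geq0$. If $\DF=0$, then $\X$ has smooth central fibre, and after a base change $t\mapsto t^d$ it is isomorphic to $\X_{b,v}$ for some integral $v\in\mfm$.
\end{theorem}

\begin{proof}
An $S^1$-invariant Fubini--Study metric on $\L$ gives smooth potentials $\psi_\tau$ on $X$, where $t=e^{-\tau}$. By \cite{BHJ19},
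$$\lim_{\tau\to\infty}\frac{\M(\psi_\tau)}{2\tau}=\DF-(\X_0-\X_{0,\mathrm{red}})\cdot\L^n.$$
As $\M$ is bounded below, $\DF\geq0$. If $\DF=0$, then $\X_0$ is reduced and $\M(\psi_\tau)=o(\tau)$. There is a geodesic ray $\ell_\tau$ from $0$ with $\ell_\tau-\psi_\tau$ uniformly bounded \cite{PS,Ber16}. By Theorem \ref{thm:coercive} (i), there are $w_T\in\mfm$ with $e^{w_T}\in G_r$ and $d_1(\ell_T,\phi_{e^{w_T}})=o(T)$.

Put $T'=\max(T,|w_T|)$. Along a subsequence, $w_T/T'\to v$ and $T/T'\to\beta$, with $\max(\beta,|v|)=1$. Let $u^T_\tau$ be the geodesic from $0$ to $\phi_{e^{w_T}}$, parametrised by $[0,T']$. By convexity of the distance, $d_1(u^T_\tau,\ell_{\tau T/T'})\to0$ for each fixed $\tau$. Corollary \ref{cor:quasi} then gives
\begin{equation}\label{eq:bounded}
e^{\tau v}b\in Y_r,\qquad|\psi_{\beta\tau}-\phi_{e^{\tau v}}|\leq C\qquad\text{for all }\tau\geq0.
\end{equation}

Diagonalise $v$ in unitary coordinates $z_i$ on $\C^{N+1}$, with eigenvalues $\lambda_i$. The $X_s$ with $s\in Y_r$ form a compact family, and none lies in a hyperplane. So, up to bounded factors,
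$$\sup_X\frac{|z_i|^2}{|z|^2}e^{-\phi_{e^{\tau v}}}\asymp e^{-2\lambda_i\tau}\sup_{X_{e^{\tau v}b}}\frac{|z_i|^2}{|z|^2}\asymp e^{-2\lambda_i\tau}.$$
If $\beta=0$, then \eqref{eq:bounded} forces $v=0$, which is impossible. After rescaling $v$ we may thus take $\beta=1$.

Since $\X_0$ is reduced, a power of the invariant extension of $z_i$ to $\X$ equals an integer power of $t$ times a holomorphic section which does not vanish identically on $\X_0$. So the same supremum, computed with $\psi_\tau$, has a rational exponent. By \eqref{eq:bounded}, $\lambda_i\in\Q$.

Choose $d$ with $dv$ integral. The base change $\X'$ of order $d$ is normal, and has central fibre $\X_0$. On a common resolution of $\X'$ and $\X_{b,dv}$, the two polarisations differ by a divisor supported over $0$. By \eqref{eq:bounded} their metrics differ by a bounded function, so this divisor vanishes. Both polarisations are relatively ample, so $\X'\cong\X_{b,dv}$.
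\end{proof}

\section{$Z$-critical metrics on asymptotically $Z$-polystable manifolds}

We now prove Theorem \ref{thm:main}. Let $\mfh$ be the kernel of $\D$ on real functions on $X_0$. The map $v\mapsto h_v=\frac{d}{d\tau}\big|_{0}\phi_{e^{\tau v}}$ is an isomorphism $\mfm\to\mfh$. Let $\scP_{\epsilon,s}(\psi)$ denote $\scP_\epsilon(\omega_s+dd^c\psi)$, computed on $X_s$ and extended to $s\in B$ as in Section \ref{sec:slice}.

\subsection{Reduction to the slice}

\begin{proposition}\label{prop:reduce}
After shrinking $B$, for $s\in B$ and all small $\epsilon\geq0$ there is a smooth function $\psi_{\epsilon,s}\perp\mfh$ with $\scP_{\epsilon,s}(\psi_{\epsilon,s})\in\mfh$. It is the only such function in a fixed $C^\infty$-neighbourhood of $0$. It depends smoothly and $K$-equivariantly on $s$, and is $O(|s|+\epsilon)$ in each $C^q$ as $(s,\epsilon)\to0$. Moreover $\psi_{\epsilon,s}\to\psi_{0,s}$ in $C^6(B\times X_0)$ as $\epsilon\to0$.
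\end{proposition}

\begin{proof}
Put $\delta=\epsilon^m$, with $m$ as in Definition \ref{def:elliptic}. In the fourth-order case put $\delta=0$, and work in $H^{q+4}$. Fix a large $q$, write $\|\cdot\|_q$ for the $H^q$-norm, and set
$$\|f\|_{q,\delta}=\|f\|_q+\delta\|f\|_{q+2}.$$
Moser's inequality $\|fg\|_{q+2}\leq C(\|f\|_{q+2}\|g\|_{L^\infty}+\|f\|_{L^\infty}\|g\|_{q+2})$ makes this an algebra norm, uniformly in $\delta$. By the corresponding inequality for compositions, composing with a smooth function is a smooth operation for this norm, with derivatives bounded on bounded sets uniformly in $\delta$.

By \eqref{eq:P}, $\scP_{\epsilon,s}-\scP_{0,s}$ is a sum of terms $\epsilon a_1$ and $\delta a_2\nabla^ia_3$, where $i\leq2$ and the $a_j$ are smooth functions of $\epsilon$, $s$ and the $4$-jet of $\psi$. So $(s,\psi)\mapsto\scP_{\epsilon,s}(\psi)\in H^q$ is smooth on a fixed ball for $\|\psi\|_{q+4,\delta}$, and its derivatives of each order are bounded independently of $\epsilon$.

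Its linearisation at $(0,0)$ is $-(\D^*\D+\delta P)+O(\epsilon)$ in these norms, where $P$ is elliptic of order six with positive symbol. G\aa rding's inequality gives $\langle\D^*\D\psi,P\psi\rangle_q\geq-C\|\psi\|_{q+4}^2$. Hence
$$\|(\D^*\D+\delta P)\psi\|_q^2\geq\|\D^*\D\psi\|_q^2+\delta^2\|P\psi\|_q^2-C\delta\|\psi\|_{q+4}^2\geq C^{-1}\|\psi\|_{q+4,\delta}^2$$
for $\psi\perp\mfh$ and small $\delta$, by the elliptic estimates for $\D^*\D$ and $P$. The $\mfh$-component of $(\D^*\D+\delta P)\psi$ is $O(\delta\|\psi\|_0)$, and the operator has index zero. So, after projecting to $\mfh^\perp$, the linearisation is invertible on $\mfh^\perp$ with uniformly bounded inverse.

Since $\scP_{\epsilon,s}(0)=O(|s|+\epsilon)$, the implicit function theorem gives a solution of this size. It is unique in a ball of fixed radius, hence equivariant, and its $s$-derivatives are uniformly bounded. It is smooth by elliptic regularity. By uniqueness, the solutions obtained for different $q$ agree near $(s,\epsilon)=0$.

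The function $\psi_{0,s}$ solves the $\epsilon$-equation up to $O(\epsilon)$, so $\|\psi_{\epsilon,s}-\psi_{0,s}\|_{q+4}=O(\epsilon)$. Interpolating with the bounds on the $s$-derivatives gives the last claim.
\end{proof}

\subsection{The moment map}
Put $\Psi_\epsilon(s,z)=\psi_{\epsilon,s}(\pi(z))$ on $B\times U$, and $\omega_{\epsilon,s}=\omega_s+dd^c\psi_{\epsilon,s}$. The reduced energy
$$e_\epsilon(g)=E_\epsilon\big(\phi_g+\Psi_\epsilon(gb,g\,\cdot\,)\big),\qquad g\in G_r,$$
is invariant under left multiplication by $K$. For $s\in Y_r$ and $v\in\mfm$, define
$$\mu_\epsilon(s)(v)=-\int_{X_s}(h_v+v\cdot\Psi_\epsilon)\,\scP_\epsilon(\omega_{\epsilon,s})\,\omega_{\epsilon,s}^n,\qquad\chi_\epsilon=\mu_\epsilon(0),$$
where $v\cdot\Psi_\epsilon$ is the derivative along the action on $B\times U$. The map $\mu_\epsilon$ is $K$-equivariant and extends smoothly to $B$, and $\chi_\epsilon=O(\epsilon)$. By (E), $\mu_\epsilon(gb)(v)$ is the derivative of $e_\epsilon(e^{\tau v}g)$ at $\tau=0$.

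\begin{proposition}\label{prop:moment}
There is $c_0>0$ such that the following hold for small $r$ and $\epsilon$, all $s\in Gb\cap Y_r$ and all $v\in\mfm$.
\begin{enumerate}[(i)]
\item $\mu_\epsilon(s)=0$ if and only if $\scP_\epsilon(\omega_{\epsilon,s})=0$.
\item $\frac{d}{d\tau}\big|_0\mu_\epsilon(e^{\tau v}s)(v)\geq c_0|vs|^2$.
\item If $e^{\tau v}s$ is bounded for $\tau\geq0$, then $\mu_\epsilon(e^{\tau v}s)(v)\to\chi_\epsilon(v)$. Consequently
\begin{equation}\label{eq:weight}
\chi_\epsilon(v)-\mu_\epsilon(s)(v)\geq c_0\int_0^\infty|ve^{\tau v}s|^2\,d\tau.
\end{equation}
\item If in addition $v$ is integral, then $\chi_\epsilon(v)=2\DF_\epsilon(\X_{s,v})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The function $\scP_\epsilon(\omega_{\epsilon,s})$ lies in $\mfh$, and $v\cdot\Psi_\epsilon=O(|s|+\epsilon)|v|$. So the pairing which defines $\mu_\epsilon$ is a small perturbation of the $L^2$-product on $\mfh$, and is non-degenerate.

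(ii) In the graph charts of Section \ref{sec:slice}, consider the form $\hat\omega+dd^c\Psi_\epsilon$, the curvature of the vertical tangent bundle, and $\theta$. Each is the restriction of a smooth form defined for all $s\in B$, and these forms converge uniformly as $\epsilon\to0$. By \eqref{eq:fibre} and a partition of unity, $dd^ce_\epsilon$ is therefore the pullback under $g\mapsto gb$ of a $(1,1)$-form $\Omega_\epsilon$ on $B$, and $\Omega_\epsilon\to\Omega_0$ uniformly. By $K$-invariance, the derivative in (ii) is a fixed multiple of $\Omega_\epsilon(vs,\overline{vs})$. So it suffices to treat $\epsilon=0$. In that case the derivative is the second variation of the K-energy,
$$\|\D\dot\phi\|_{L^2}^2-\int c(\phi)(S-\hat S)\,\omega_{0,s}^n.$$
Since $S-\hat S=O(r)$, Lemma \ref{lem:path} with $\Psi=\Psi_0$ gives the claim.

(iii) Let $v'\in\mfm$ commute with $v$. The derivative of $\mu_\epsilon(\cdot)(v)$ in the direction $v's$ is a mixed second derivative of $e_\epsilon$. By $K$-invariance it is a multiple of the real part of the Hermitian form of $\Omega_\epsilon$ on $(vs,v's)$, so it is $O(|vs||v's|)$. By continuity this bound holds on all of $Y_r$.

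The limit $s'$ of $e^{\tau v}s$ is fixed by $v$. Lemma \ref{lem:git} (i) provides $v'$ commuting with $v$ such that $e^{\tau v'}s'\to0$ within $Y_r$. Along this path $v$ acts trivially, so $\mu_\epsilon(\cdot)(v)$ is constant. Thus $\mu_\epsilon(s')(v)=\chi_\epsilon(v)$. Integrating (ii) gives \eqref{eq:weight}.

(iv) Over $|t|\leq1$, the test configuration $\X_{s,v}$ maps holomorphically to $B\times U$. So $\hat\omega+dd^c\Psi_\epsilon$ and $\theta$ define smooth forms on it. Extend the potentials to $|t|>1$ so that they are independent of $t$ near infinity. Then $\eta_\epsilon$ is smooth on the compactification, and has integral $\DF_\epsilon(\X_{s,v})$. By \eqref{eq:fibre}, this integral is half the limiting slope of $e_\epsilon$ in $\tau=-\log|t|$.
\end{proof}

\subsection{Stability implies existence}
Suppose $(X,L)$ is asymptotically $Z$-polystable. We first make the stability inequalities uniform, and extend them to irrational directions.

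\begin{lemma}\label{lem:uniform}
There is $\epsilon_1>0$ with the following property for $0<\epsilon<\epsilon_1$. If $s\in Gb\cap Y_r$, $v\in\mfm$ and $e^{\tau v}s\to s'$, then $\chi_\epsilon(v)\geq0$, with equality only if $s'\in Gb$.
\end{lemma}

\begin{proof}
Conjugating by $K$, we may assume $v$ lies in a fixed maximal abelian subspace of $\mfm$. The elements of this subspace for which the limit exists form a rational polyhedral cone. The cone depends only on the set of weights occurring in $s$, so only finitely many cones arise. Choose integral generators $v_i$ for each of them. By Proposition \ref{prop:moment} (iv), $\chi_\epsilon(v_i)$ is a rational function of $\epsilon$, and it is non-negative for small $\epsilon$. Choose $\epsilon_1$ so that each of these functions is either identically zero or positive on $(0,\epsilon_1)$.

Write $v=\sum a_iv_i$ with $a_i\geq0$. Then $\chi_\epsilon(v)\geq0$. If equality holds, the integral vector $v'=\sum_{a_i>0}v_i$ has $\DF_\epsilon(\X_{s,v'})\equiv0$, so $\X_{s,v'}$ is a product. Its central fibre is $X_{s'}$, so $s'\in Gb$ by Lemma \ref{lem:git} (ii).
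\end{proof}

\begin{proof}[Proof that (i) implies (ii) in Theorem \ref{thm:main}]
Move $b$ within $Gb\cap Y_r$ so that a maximal compact torus $T$ of its stabiliser lies in $K$. This is possible by conjugacy of maximal tori and Lemma \ref{lem:git} (i). Let $H$ be the centraliser of $T$, and let $\mathfrak n$ be the orthogonal complement of $i\Lie T$ in $\mfm\cap\Lie H$. Fix a small $\epsilon>0$.

Lemma \ref{lem:uniform}, applied to $\pm v$, shows that $\chi_\epsilon$ vanishes on $i\Lie T$. By Proposition \ref{prop:moment} (iii), $e_\epsilon$ is therefore $T^\C$-invariant on $H\cap G_r$. The set
$$\{v\in\mathfrak n:\ e^v\in G_r,\ e_\epsilon(e^v)\leq e_\epsilon(1)\}$$
is closed, and it is star-shaped by convexity. If it were unbounded, it would contain a ray $\R_{\geq0}v$, and then $\chi_\epsilon(v)\leq0$. But the limit of $e^{\tau v}b$ is fixed by a torus of larger dimension than $T$, so is not in $Gb$. This contradicts Lemma \ref{lem:uniform}. Hence $e_\epsilon$ attains its minimum on $H\cap G_r$, say at $h$. Put $s=hb$.

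Take $v$ as in Lemma \ref{lem:git} (i) for $s$ and $H$. The path $e^{\tau v}h$ stays in $H\cap G_r$, so $\mu_\epsilon(s)(v)\geq0$. By \eqref{eq:weight},
$$\tfrac12c_0|s|^2\leq\chi_\epsilon(v)\leq C\epsilon.$$
So the minimum is interior for small $\epsilon$, and $\mu_\epsilon(s)$ vanishes on $\mfm\cap\Lie H$. As $\mu_\epsilon(s)$ is $T$-invariant, it vanishes on all of $\mfm$. Thus $\omega_{\epsilon,s}$ is a $Z_k$-critical metric on $X_s\cong X$. Since $|s|=O(\epsilon^{1/2})$, these metrics converge smoothly to $\omega_0$.
\end{proof}

The forms $\theta$ converge as well, by (E), so these metrics also satisfy (iii).

\subsection{Existence implies stability}

\begin{proof}[Proof that (iii) implies (i) in Theorem \ref{thm:main}]
Let $\omega_j$ be the given metrics, and $\epsilon_j=1/k_j$. By \eqref{eq:P}, $S(\omega_j)\to\hat S$ uniformly. Theorem \ref{thm:coercive} (ii) gives $g_j\in G$ with $s_j=g_jb\to0$, such that $\omega_j$ corresponds to $\omega_{s_j}+dd^cu_j$, where $u_j$ is bounded in $W^{4,p}$ and tends to zero. All covariant derivatives of $S(\omega_j)$ are bounded, so Schauder estimates give $u_j\to0$ in $C^\infty$.

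We check that the same holds in the rank one case with $c>0$, assuming only that $\Ric\omega_j$ and $\theta$ are bounded. By \eqref{eq:rankone}, the function $w=S-\hat S+\epsilon B_\epsilon$ satisfies $(1-c\epsilon\Delta)w=-\epsilon A'_\epsilon$. The maximum principle gives $w=O(\epsilon)$, so Theorem \ref{thm:coercive} (ii) again applies. Suppose that $u_j$ is bounded in $W^{2i+4,p}$ for all $p$. Then $\Delta^iA'_\epsilon$ is bounded in $L^p$. Since $(1-c\epsilon\Delta)^{-1}$ is a contraction on $L^p(\omega_j^n)$, the equation gives
$$c\|\Delta^{i+1}w\|_{L^p}\leq2\|\Delta^iA'_\epsilon\|_{L^p}.$$
So $w$ is bounded in $W^{2i+2,p}$. The elliptic estimate for the scalar curvature, followed by Moser's inequality and the Ricci bound, now gives
$$\|u_j\|_{W^{2i+6,p}}\leq C+C\epsilon_j\|B_{\epsilon_j}\|_{W^{2i+2,p}}\leq C+C\epsilon_j\|u_j\|_{W^{2i+6,p}}.$$
Absorbing the last term and using induction, $u_j\to0$ in $C^\infty$.

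Next we arrange that $u_j\perp\mfh$. Replacing $g_j$ with $e^vg_j$ replaces $u_j$ with $(u_j-\phi_{e^v})\circ e^{-v}$. As a function of $v\in\mfm$, the $\mfh$-component of this potential converges in $C^1$ to a map which vanishes at $0$ and has differential $v\mapsto-h_v$ there. So it has a zero $v_j\to0$, and we make this replacement. Uniqueness in Proposition \ref{prop:reduce} gives $u_j=\psi_{\epsilon_j,s_j}$. Hence $\mu_{\epsilon_j}(s_j)=0$ for large $j$.

Let $(\X,\L)$ be a test configuration. By Theorem \ref{thm:zero} we may assume $\DF=0$. Base change multiplies $\DF_\epsilon$ by its degree and preserves the central fibre, so we may also assume $\X=\X_{b,v}$. Put $b'=\lim e^{\tau v}b$.

Write $g_j=\kappa_jp_j$, where $\kappa_j\in K$ and $p_j$ lies in the parabolic subgroup on which $\bar p=\lim e^{\tau v}pe^{-\tau v}$ exists. Then $p_jb$ is a zero of $\mu_{\epsilon_j}$, and $e^{\tau v}p_jb\to\bar p_jb'$. By \eqref{eq:weight},
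$$2\DF_{\epsilon_j}(\X,\L)=\chi_{\epsilon_j}(v)\geq0.$$
Equality forces $v$ to fix $p_jb$. In that case $b'\in Gb$, and $\X$ is a product. As $\DF_\epsilon$ is rational in $\epsilon$, its sign along the sequence $\epsilon_j$ is its sign for all small $\epsilon$. This proves (i). Finally, (ii) implies (iii) when the convergence is understood to include $\theta$, as it does for the metrics constructed above.
\end{proof}

\begin{corollary}\label{cor:all}
Let $Z$ have rank one, with $\Rea(a_2\rho_{n-2})>0$ and $\Theta=1$, and let $(X,L)$ be any smooth polarised variety. The following are equivalent:
\begin{enumerate}[(i)]
\item $(X,L)$ is analytically K-semistable and asymptotically $Z$-polystable;
\item for all $k\gg0$ there are $Z_k$-critical metrics in $c_1(L)$ whose diameter, curvature and covariant derivatives of curvature are bounded independently of $k$.
\end{enumerate}
\end{corollary}

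\begin{proof}
By Theorem \ref{thm:main}, we need only show that (ii) implies analytic K-semistability. The volume is fixed, so by Cheeger--Gromov compactness a subsequence of the metrics, together with the Hermitian line bundles, converges smoothly to a polarised manifold $(X_0,L_0)$. The limit metric is cscK by \eqref{eq:P}. Embedding by orthonormal sections of a high power of $L$ shows that $[X_0]$ lies in the closure of the orbit of $[X]$ in the Hilbert scheme. The stabiliser of $[X_0]$ is reductive. By the Luna slice argument of \cite{Don12}, $[X_0]$ is then the limit of a point of that orbit under a one-parameter subgroup.
\end{proof}

\section{$Z$-critical metrics on a K-unstable threefold}

We prove Theorem \ref{thm:counter} using the Calabi ansatz, for which we refer to \cite{ACGT}.

\subsection{The threefold}
Let $C$ be a connected \'etale double cover of a curve of genus $10$, with deck involution $\sigma$. Let $A$ be the pullback to $C$ of a line bundle of degree one. The hyperbolic metric $\omega_C\in c_1(A)$ has $\Ric\omega_C=-18\omega_C$. Write $A_i$ and $\omega_i$ for the pullbacks to $C\times C$. Put $\tilde X=\pr(A_1\oplus A_2)$, with its two distinguished sections $D_\pm$.

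The map $(z_1,z_2)\mapsto(\sigma z_2,z_1)$ generates a free action of $\mathbb Z/4$. It lifts to $\tilde X$, exchanging $D_+$ and $D_-$. Let $X$ be the quotient, and let $L$ be induced by $2(A_1+A_2)+D_++D_-$. The holomorphic vector fields on $\tilde X$ are spanned by the generator of fibre scaling, and the action reverses its sign. So $X$ has discrete automorphism group.

Let $\xi$ be the logarithm of the squared norm of the fibre coordinate, so that $dd^c\xi=\omega_1-\omega_2$. Consider $\omega=2(\omega_1+\omega_2)+dd^cf(\xi)$. Put $x=f'(\xi)\in(-1,1)$, regard $\varphi=f''(\xi)$ as a function of $x$, and set $p=4-x^2$ and $F=p\varphi$. We obtain a K\"ahler metric in $c_1(L)$ on $X$ whenever
\begin{equation}\label{eq:bc}
F\in C^\infty[-1,1]\text{ is even},\quad F>0\text{ on }(-1,1),\quad F(1)=0,\quad F'(1)=-3.
\end{equation}

Put $p_1=2+x$, $p_2=2-x$ and $b_i=p_i'/p_i$. In the natural unitary frame, the curvature is determined by the components $R_{ij}=R_{i\bar ij\bar j}$. For $i=1,2$ these are
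$$R_{ii}=-\frac{18}{p_i}-2\varphi b_i^2,\qquad R_{12}=-\varphi b_1b_2,\qquad R_{i3}=-(\varphi b_i)',\qquad R_{33}=-\varphi''.$$
With $y=F'/p$, the Ricci eigenvalues are $-(18+y)/p_1$, $-(18-y)/p_2$ and $-y'$. Also $\Delta u=(Fu')'/p$ for functions $u$ of $x$. Set
$$Q=\frac{6\,c_2(\omega)\wedge\omega}{\omega^3}=\frac12\Big(S^2-2|\Ric|^2+\sum_iR_{ii}^2+4\sum_{i<j}R_{ij}^2\Big),\qquad\gamma=\frac{4+3x^2}{p^2}.$$
Substitution gives
\begin{equation}\label{eq:ids}
\begin{gathered}
pS=-72-F'',\qquad p(\sigma_2-\Delta S)=324-\Big(FS+\frac{F'^2}{2p}\Big)'',\\
pQ=324+\Big(\frac{72F+\gamma F^2}{p}\Big)''.
\end{gathered}
\end{equation}

The solution of $S=\text{constant}$ with the boundary values \eqref{eq:bc} is the extremal polynomial
$$H_0=\tfrac3{44}(1-x^2)(23x^2-1),$$
which is negative near $0$. The deformation to the normal cone of $D_+$ or $D_-$, with rational parameter $t\in(0,1)$, has Donaldson--Futaki invariant a positive multiple of $H_0(1-t)$ \cite{ACGT}. The sections are disjoint, so the invariants add when both are blown up, and the polarisation remains relatively ample for $t<1$. This test configuration descends to $X$, and its invariant is negative for $t$ near $1$. So $(X,L)$ is K-unstable.

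\subsection{The ordinary differential equation}
Both charges have the form
$$ik^3L^3-k^2K_X\cdot L^2+k(cK_X^2+2\beta c_2(X))\cdot L,$$
with $(c,\beta)=(1,20)$ or $(-1,0)$. For $c_2$, the second integral in the definition of $\tilde Z$ is a multiple of $\int dd^c\psi\wedge\Ric\omega\wedge\omega$, which vanishes. Also $\Ima\tilde Z_k=k^3$, so the positivity condition is automatic. Hence $\omega$ is $Z_k$-critical if and only if
$$S+\epsilon\big(c(\sigma_2-\Delta S)+\beta Q\big)\ \text{ is constant}.$$
The only sixth-order term is $-c\epsilon\Delta S$, so $Z^+$ is elliptic.

Put $q=p-72\epsilon(c+\beta)$. Let $H$ be the even polynomial determined, together with a constant $C_\epsilon$, by
$$H''=-72+324\epsilon(c+\beta)-C_\epsilon p,\qquad(pH)(1)=\tfrac92c\epsilon,\qquad(pH)'(1)=-3q(1).$$
Then $H\to H_0$ as $\epsilon\to0$. By \eqref{eq:ids}, it suffices to find $F$ satisfying \eqref{eq:bc} and
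\begin{equation}\label{eq:F}
qF-c\epsilon\big(FF''-\tfrac12F'^2\big)-\beta\epsilon\gamma F^2=pH.
\end{equation}
In terms of $w=\sqrt F$, this reads
\begin{equation}\label{eq:w}
2c\epsilon w''+\beta\epsilon\gamma w=\frac qw-\frac{pH}{w^3}.
\end{equation}

\begin{lemma}
If $w$ is a positive even solution of \eqref{eq:w} on $(-1,1)$ which tends to $0$ at the endpoints, then $F=w^2$ satisfies \eqref{eq:bc}.
\end{lemma}

\begin{proof}
Near $x=1$ we have $w''=-(\frac94+o(1))w^{-3}$. So $w$ is decreasing there, and $w'^2=(\frac94+o(1))w^{-2}$. That is, $F'\to-3$. Differentiating \eqref{eq:F} gives
$$c\epsilon FF'''=(qF-\beta\epsilon\gamma F^2-pH)'.$$
The right-hand side is a smooth function of $(x,F,F')$, and it vanishes at $(1,0,-3)$ by the choice of $H$.

Put $d=1-x$. We obtain in turn $F'''=O(1/d)$, then $F'+3=O(d|\log d|)$, and then $F'''=O(|\log d|)$. So $F$ is $C^2$ up to $x=1$. If $F\in C^j$ with $j\geq2$, the right-hand side is $C^{j-1}$ and vanishes at $1$. Dividing by $F$ gives $F'''\in C^{j-2}$. Hence $F$ is smooth.
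\end{proof}

It remains to produce such a solution for each small $\epsilon>0$.

\subsection{The charge $Z^+$}
The equation is $w''+10\gamma w=\Phi$, where
$$\Phi=\frac1{2\epsilon}\Big(\frac qw-\frac{pH}{w^3}\Big).$$
For small $\epsilon$ there is $x_0\in(\frac15,\frac14)$ such that $H<0$ on $[0,x_0)$ and $H>0$ on $(x_0,1]$. Thus $\Phi>0$ on $[0,x_0]$. On each interval $[x',1]$ with $x'>x_0$, the function $\Phi$ is bounded above independently of $w$.

On $[0,1]$ we have $\pi^2/4<10\gamma<\pi^2$. Let $w_0$ solve $w_0''+10\gamma w_0=0$ with $w_0(0)=1$ and $w_0'(0)=0$. By Sturm comparison, its first zero $x_1$ lies in $(\frac12,1)$. For the same reason, the kernel $\mathcal K(x,x')$ in the variation of constants formula is positive for $0\leq x'<x\leq1$.

For $\alpha>0$, let $w$ solve the equation with $w(0)=\alpha$ and $w'(0)=0$. Then
\begin{equation}\label{eq:voc}
w(x)=\alpha w_0(x)+\int_0^x\mathcal K(x,x')\Phi(x')\,dx'.
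\end{equation}
In particular $w>0$ on $[0,x_0]$. Beyond $x_0$ the second derivative $w''$ is locally bounded above, so the solution continues until it tends to zero. Let $\mathcal A_+$ be the set of $\alpha$ for which $w>0$ on $[0,1]$. Let $\mathcal A_-$ be the set for which $w$ tends to zero at a point of $(x_0,1)$.

The set $\mathcal A_+$ is open. So is $\mathcal A_-$: at such a zero $w'\to-\infty$, and the upper bound on $w''$ then forces all nearby solutions to vanish before $1$.

Large $\alpha$ lie in $\mathcal A_-$. Indeed, choose $x_2\in(\frac12,x_1)$ such that the tangent line to $w_0$ at $x_2$ vanishes before $1$. As $\alpha\to\infty$, we have $w/\alpha\to w_0$ in $C^1[0,x_2]$, and $(w/\alpha)''\leq C/\alpha$ beyond $x_2$.

Small $\alpha$ lie in $\mathcal A_+$. To see this, put $J=\int_0^{1/8}\Phi$. On $[0,\frac18]$ we have $\Phi\geq C^{-1}/w$, while \eqref{eq:voc} gives $w\leq C(\alpha+Jx)$. Hence $J\to\infty$ as $\alpha\to0$. Choose $\Lambda$ such that $\Phi>0$ whenever $w\geq\Lambda$. For $x\in[x_0,1]$, formula \eqref{eq:voc} gives $w(x)\geq C^{-1}J-C\alpha$ as long as $w\geq\Lambda$ on $[x_0,x)$. For small $\alpha$ this lower bound exceeds $\Lambda$, so it persists up to $x=1$.

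Since $(0,\infty)$ is connected, some $\alpha$ lies in neither set. The corresponding solution is positive on $[0,1)$ and tends to zero at $1$, as required.

\subsection{The charge $Z^-$}
The equation is $-2\epsilon w''=q/w-pH/w^3$, with $q\geq p\geq3$. We use sub- and supersolutions. Put $z=1-x^2$ and $\zeta=az\sqrt{1-\log z}$. The product $\zeta\zeta''$ is bounded on $(-1,1)$, so we may fix $a>0$ with $-\zeta\zeta''\leq\frac34$.

Since $H(\pm1)=-\frac32\epsilon$, we have
$$2H\leq Cz-3\epsilon\leq\frac{C^2z^2}{12\epsilon},$$
with $C$ independent of $\epsilon$. As $\zeta/z\to\infty$ at the endpoints, it follows that $2H\leq\zeta^2/\epsilon$ on $(-1,1)$ for small $\epsilon$. So $\underline w=\epsilon^{-1/2}\zeta$ satisfies
$$-2\epsilon\underline w''\leq\frac3{2\underline w}\leq\frac q{\underline w}-\frac{pH}{\underline w^3},$$
and is a subsolution. For large $\Lambda$, the function $\overline w=\Lambda z^{1/2}$ lies above $\underline w$. It is a supersolution, because $-\overline w''=\Lambda z^{-3/2}$.

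On each interval $[-1+\frac1j,1-\frac1j]$, monotone iteration gives an even solution between $\underline w$ and $\overline w$. A subsequence converges locally smoothly to a positive even solution on $(-1,1)$, which tends to zero at the endpoints. This completes the proof of Theorem \ref{thm:counter}.

\end{document}
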